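\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fa}{\mathfrak a}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cG}{\mathcal G}
\newcommand{\sX}{\mathsf X}\newcommand{\sR}{\mathsf R}\newcommand{\sD}{\mathsf D}\newcommand{\sg}{\mathsf g}

\begin{document}
\title{The circular maximal theorem on nilpotent groups of step three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal operator over horizontal spheres is shown to be bounded on $L^p$ for all $p>2$ on every nilpotent Lie group of step at most three. The range is sharp for the stratified groups of rank two, including the Engel and Cartan groups. The restriction on the step is also sharp: the statement is false in every step larger than three.
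\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a simply connected nilpotent Lie group with Lie algebra $\mathfrak g$. Fix a subspace $V\subseteq\mathfrak g$ of dimension $d\ge2$ with an inner product, and let $\mu$ be the normalised measure on its unit sphere. For $f\in C_c(G)$ set
\[
A_tf(x):=\int f(x\exp(t\omega))\,d\mu(\omega),\qquad Mf:=\sup_{t>0}|A_tf|.
\]
The principal case is that of a stratified group with first layer $V$; then $d$ is called the rank.

On $\R^d$ the operator $M$ is bounded on $L^p$ exactly when $p>d/(d-1)$, by Stein \cite{St} for $d\ge3$ and Bourgain \cite{Bo} for $d=2$ (see also \cite{MSS}). Nevo and Thangavelu \cite{NeT} introduced $M$ on the Heisenberg groups $\mathbb H^n$. For $n\ge2$ the Euclidean range was obtained by M\"uller and Seeger \cite{MS} and by Narayanan and Thangavelu \cite{NaT}. Ryu and Seeger \cite{RyS} extended it to all groups of step two with $d\ge3$. These proofs rest on an $L^2$ maximal estimate, which is false for $d=2$.

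On $\mathbb H^1$, Beltran, Guo, Hickman and Seeger \cite{BGHS} proved boundedness for $p>2$ on Heisenberg radial functions; see also Lee and Lee \cite{LL}. A solution for general functions was announced in the preprint arXiv:1906.04627, but later work \cite{LL,Kim} lists the problem as open, and \cite{RoS} explains why decoupling does not settle it. In higher step the lacunary operator is understood \cite{GHW}. We know of no published bound for $M$ on any stratified group of step three.

Here we determine the steps in which Bourgain's theorem survives.

\begin{theorem}\label{main}
If $G$ has step at most three, then for $2<p\le\infty$,
\[
\|Mf\|_{L^p(G)}\le C_p\|f\|_{L^p(G)},
\]
where $C_p$ depends only on $p$.
\end{theorem}

This covers the Engel group, the Cartan group and every other group of step three, whatever the rank, as well as $\mathbb H^1$. For stratified groups of rank two the range is sharp: multiply Stein's planar counterexample by a cutoff in the remaining variables. For $d\ge3$ we make no claim of sharpness.

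\begin{theorem}\label{sharp}
If $M$ is bounded on $L^p$ of the free nilpotent group of rank two and step $r\ge2$, then $p\ge 3-\frac2{r-1}$.
\end{theorem}

Thus $M$ is bounded for all $p>2$ on all groups of step $r$ if and only if $r\le3$. We leave open whether some finite $p$ always works in higher step.

The proof uses the multilinear restriction theorem of Bennett, Carbery and Tao \cite{BCT}, the broad--narrow dichotomy of Bourgain and Guth \cite{BG}, and Christ's method of refinements \cite{Ch} in the form used by Tao and Wright \cite{TW}. The use of iterated flows to detect curvature goes back to Christ, Nagel, Stein and Wainger \cite{CNSW}. Lines in a frequency surface play a role similar to ours in the work of Demeter and Wu \cite{DW} on the hyperbolic paraboloid.

\subsection*{Structure of the paper}
Section~\ref{s2} outlines the argument. Section~\ref{s3} reduces a local form of Theorem~\ref{main} to two estimates on the Cartan group, and Section~\ref{s4} contains the geometry. The first estimate is proved in Section~\ref{s5}, the second in Sections~\ref{s6} and~\ref{s7}. Section~\ref{s8} passes to the global maximal function, and Section~\ref{s9} proves Theorem~\ref{sharp}.

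\subsection*{Notational conventions}
The letters $C,c$ denote positive constants which may change from line to line. When they occur as exponents they are absolute, unless stated otherwise. We fix a smooth $\chi_0$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The \emph{spectrum} of a function is the support of its Fourier transform. For a cube or ball $Q\subset\R^6$ of size $R$ we put $\omega_Q(w):=(1+\operatorname{dist}(w,Q)/R)^{-100}$, and $B_R:=B(0,R)$.

Two standard facts are used without comment. Functions whose spectra have boundedly overlapping $R^{-1}$-neighbourhoods are almost orthogonal in $L^2(\omega_Q)$. Bounded multipliers which are smooth at scale $R^{-1}$ are bounded on $L^2(\omega_Q)$.

\section{Proof strategy}\label{s2}

It is enough to treat circles in the Cartan group. At frequency $\lambda$ the averages gain $\lambda^{-1/2}$ in space-time $L^2$, up to a logarithm, and hence $\lambda^{-1/p}$ in $L^p$. The supremum in $t$ costs exactly $\lambda^{1/p}$, so any further power of $\lambda$ would suffice.

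In the plane this power comes from local smoothing for the wave equation. Here it cannot be seen after freezing coefficients. The frequency cone is a union of two-dimensional planes, and on each of them the frozen operator is the planar X-ray transform, for which $\lambda^{-1/p}$ is sharp. We proceed as follows.

\begin{enumerate}
\item[i)] The $L^2$ bound shows that, for bounded $f$, the averages are nearly maximal on a set of measure at most about $\lambda^{-1}\|f\|_2^2$. If this is attained, then that set carries most of their $L^2$ mass.
\item[ii)] Such concentration is incompatible with multilinear restriction estimates, unless each large value comes from just one of the planes. We prove this at the finest available angular scale.
\item[iii)] It follows that the wave packets of $f$ form a set in phase space which is nearly invariant under two explicit flows. Since $f$ is bounded, this set is at most six-dimensional. The orbits of the flows have dimension at least seven, and this discrepancy yields the gain.
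\end{enumerate}

\section{Reduction to the Cartan group}\label{s3}

\subsection{Transference}
Let $\F$ be the Cartan group, the free nilpotent group of rank two and step three. Each orthonormal pair in $V$ determines a homomorphism $\F\to G$, and so a measure preserving action of $\F$ on $G$. The measure $\mu$ is an average of the uniform measures on great circles. By Calder\'on's transference principle \cite{Ca} and Minkowski's inequality, it suffices to prove Theorem~\ref{main} for $G=\F$, with $V$ the first layer.

Identify $V$ with $\mathbb C$, and write $u\cdot v:=\operatorname{Re}u\bar v$ and $u\wedge v:=iu\cdot v$. Then $[u,v]=(u\wedge v)Z$, and the third layer consists of the elements $[v,Z]$. Exponential coordinates identify $\F$ with $\R^5$.

\subsection{A local variant}
For $\fa\in C_c^\infty(\F\times(\frac12,3)\times\R)$ let
\[
Af(x,t)=A[\fa]f(x,t):=\int f(x\exp(te^{i\phi}))\,\fa(x,t,\phi)\,d\phi .
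\]
Let $P_\lambda$ be a Euclidean Littlewood--Paley projection to frequencies $|k|\sim\lambda$.

\begin{theorem}\label{local}
For $2<p<\infty$ there is $\varepsilon_p>0$ such that for $\lambda\ge1$,
\[
\big\|\sup_t|AP_\lambda f|\big\|_p\lesssim\lambda^{-\varepsilon_p}\|f\|_p .
\]
\end{theorem}

Rotations are automorphisms, so we may assume that $\fa$ is supported where $|\phi|$ is small. Write $y=(y_2,z)\in\R\times\R^4$, where $y_2$ is the imaginary part of the first layer coordinate. Our arcs are then graphs over $y_2$.

Frequencies $k=(k_2,k_z)$ with $|k_z|\le c\lambda$ contribute $O(\lambda^{-N})$ for every $N$, by integration by parts in $\phi$. We therefore call $f$ \emph{$\lambda$-localised} if its spectrum lies in $\{|k|\sim|k_z|\sim\lambda\}$, and assume that $P_\lambda f$ is of this kind and that $\lambda$ is large.

\begin{proposition}\label{L2}
There is $N$ such that for $\lambda$-localised $f$,
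\[
\|A[\fa]f\|_2^2\lesssim\lambda^{-1}(\log\lambda)\,\|\fa\|_{C^N}^2\|f\|_2^2 .
\]
\end{proposition}

\begin{proposition}\label{level}
There are $c_0,c_2>0$ with the following property. Put $h_0:=\lambda^{-c_0}$, $h_2:=\lambda^{-c_2}$ and $H:=1-\chi_0(D_t/h_2\lambda)$. If $f$ is $\lambda$-localised and $\|f\|_\infty\lesssim1$, then
\[
|\{(x,t):|HAf|\ge h_0\}|\lesssim h_0\lambda^{-1}\|f\|_2^2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{local}, assuming the propositions]
Interpolation with $L^\infty$ gives $\|AP_\lambda\|_{p\to p}\lesssim(\lambda^{-1}\log\lambda)^{1/p}$. The same bound holds for $\lambda^{-1}\partial_tAP_\lambda$, which is a sum of operators of the same type. By Bernstein's inequality in $t$, the maximal operator of $(1-H)AP_\lambda$ has norm $O((h_2\log\lambda)^{1/p})$.

For a set $E$ of finite measure the two propositions give
\[
\|HAP_\lambda1_E\|_p^p\lesssim(h_0^{p-2}\log\lambda+h_0)\lambda^{-1}|E|
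\]
for every $p>2$. By Marcinkiewicz interpolation, $\|HAP_\lambda\|_{p\to p}\lesssim\lambda^{-1/p-\varepsilon}$ for some $\varepsilon=\varepsilon(p)>0$. Now use $\sup_t|g|^p\le p\|g\|_{L^p_t}^{p-1}\|\partial_tg\|_{L^p_t}$ and H\"older's inequality.
\end{proof}

\section{Curvature considerations}\label{s4}

\subsection{Conormal directions}
We use the left invariant frame. Write a covector as $\eta=(\alpha,b,\beta)\in\mathbb C\times\R\times\mathbb C$, where $\eta(u)=\alpha\cdot u$, $\eta(Z)=b$ and $\eta([u,Z])=\beta\cdot u$. At the point $y=x\exp v$, with $v=te^{i\phi}$, the circle has tangent vector
\[
\dot\gamma(v)=\frac{1-e^{-\operatorname{ad}v}}{\operatorname{ad}v}(iv)=iv-\tfrac12|v|^2Z+\tfrac16|v|^2[v,Z].
\]
Hence $\eta$ is conormal to the circle at $y$ if and only if
\[
\Phi_\eta(v):=\alpha\cdot iv+|v|^2\big(\tfrac16\beta\cdot v-\tfrac12b\big)=0 .
\]
Pulling $\eta$ back under $(x,t)\mapsto x\exp(te^{i\phi})$ gives the covector $(a,b_0,\beta;\tau)$, where
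\begin{equation}\label{pull}
a=\alpha-iv(b-\tfrac12\beta\cdot v),\qquad b_0=b-\beta\cdot v,\qquad\tau=a\cdot e^{i\phi}=\alpha\cdot e^{i\phi}.
\end{equation}

We encode an arbitrary covector $(a,b_0,\beta;\tau)$ by the two trigonometric polynomials
\[
a^1\cdot e^{i\phi'}-\tau,\qquad a^2\cdot e^{i\phi'}+\tfrac12t^2b_0,\qquad\text{where }a^1:=a,\quad a^2:=-ita+\tfrac16t^3\beta .
\]
It arises from a conormal at $\phi$ exactly when both vanish at $\phi'=\phi$. In that case they equal $2\sin\frac{\phi'-\phi}2\,(e^{-i\phi/2}a^j)\cdot ie^{i\phi'/2}$, and their derivatives at $\phi$ are $\partial_t\Phi_\eta$ and $\partial_\phi\Phi_\eta$.

Let $\cP_k$ be the space of real polynomials of degree at most $k$ in $\sigma:=\tan\frac{\phi'}2$, and put $s:=\tan\frac\phi2$. Multiplying the two functions by $1+\sigma^2$ identifies the frequency space of $(x,t)$ with $\cP_2^2$. The conormals at $s$ become
\begin{equation}\label{model}
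\pi_s^*\theta:=(\sigma-s)\theta,\qquad\theta=(\theta_1,\theta_2)\in\cP_1^2,
\end{equation}
where $\theta_j(\sigma)=2\cos\frac\phi2\,(e^{-i\phi/2}a^j)\cdot(i-\sigma)$. Let $\det\theta$ be the determinant of the coefficient matrix of $\theta$. Then
\begin{equation}\label{dict}
|\theta(s)|\sim|\nabla\Phi_\eta(v)|,\qquad|\det\theta|\sim|\sD|,\qquad\sD:=|a|^2-\tfrac16|v|^2\,a\wedge\beta .
\end{equation}

\subsection{Strips and rays}
The \emph{flag manifold} is the ten-dimensional manifold
\[
\mathcal F:=\{(y,v,\eta):v\ne0,\ |\eta|=1,\ \Phi_\eta(v)=0\}.
\]
Let $\Pi(y,v,\eta):=(y,\eta)$, a point of the nine-dimensional cosphere bundle $S^*\F$. We work in a fixed compact set $\mathcal K:=\{|y|\le C,\ \frac14\le|v|\le4\}\subset\mathcal F$. The flag determined by $(x,t)$, $s$ and the direction of $\theta$ is denoted by $\fp((x,t),s,\theta)$.

The fibres of $\Pi$ are called \emph{rays}. They are plane curves of degree at most three, traced by the vector field $\sR:=i\nabla\Phi_\eta\cdot\partial_v$.

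The curves $s\mapsto\fp((x,t),s,\theta)$ are called \emph{strips}. Along a strip, $a$ and $\beta$ are multiplied by $e^{i\phi/2}$, up to a common real factor. From \eqref{pull} and $\Phi_\eta=0$ we obtain
\[
b=-2t^{-2}a\cdot iv+\tfrac23\beta\cdot v,\qquad\alpha=t^{-2}\bar av^2+\tfrac16iv(\beta\cdot v).
\]
Differentiating in $\phi$ shows that the strips are the orbits of the vector field $\sX$ given by $\dot y=\dot\gamma(v)$, $\dot v=iv$ and
\begin{equation}\label{X}
\dot\alpha=\tfrac32i\alpha+\tfrac1{12}|v|^2\beta,\qquad\dot b=\frac{\alpha\cdot v}{|v|^2}+\tfrac13\beta\cdot iv,\qquad\dot\beta=\tfrac12i\beta ,
\end{equation}
after projecting $\dot\eta$ to the tangent space of the unit sphere.

Put $\sg:=(\alpha\cdot v)(v\cdot\nabla\Phi_\eta)(iv\cdot\nabla\Phi_\eta)$. Along a strip each factor has the form $u\cdot e^{i\phi/2}$ with $|u|\gtrsim|\sD|$, up to normalisation. Thus, for $|\theta|=1$,
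\begin{equation}\label{gsmall}
|\{s\in[-1,1]:|\sg(\fp((x,t),s,\theta))|\le h\}|\lesssim h^{1/3}|\det\theta|^{-1}.
\end{equation}

\begin{lemma}\label{cubic}
Let $\eta\ne0$.
\begin{enumerate}
\item[i)] If $v\ne0$ and $\Phi_\eta(v)=\nabla\Phi_\eta(v)=0$, then the Hessian of $\Phi_\eta$ at $v$ is nonsingular.
\item[ii)] If $\alpha\ne0$, then $\sD$ does not vanish identically on any arc of $\{\Phi_\eta=0\}$.
\item[iii)] If $\sg(\fp)\ne0$, then the vectors $\Pi_*\sX(\fp')$, with $\fp'$ in any small arc of the ray through $\fp$, span a space of dimension six.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $|v|^{-2}\Phi_\eta$ is the sum of $|v|^{-2}\alpha\cdot iv$ and an affine function. Its Hessian determinant is $-4|\alpha|^2|v|^{-6}$. If $\alpha=0$ it is affine and nonzero, so it has no singular zero. This proves i).

Let $\alpha\ne0$. The zero set of $\Phi_\eta$ then has a smooth branch through the origin, tangent to $\alpha$. If $\Phi_\eta$ is reducible over $\R$, it is cubic and has a quadratic factor with leading part $|v|^2$. Comparing coefficients gives
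\[
\Phi_\eta=(\alpha\cdot iv)(1-e|v|^2),\qquad b=0,\qquad\beta=6ei\alpha,
\]
for some real $e\ne0$.

A polynomial vanishing on an arc vanishes on the irreducible component containing that arc. By \eqref{pull}, $\sD$ is a polynomial in $v$ and equals $|\alpha|^2$ at the origin. This proves ii) for components through the origin. On the circle $e|v|^2=1$, at a point perpendicular to $\alpha$, we have $a=-2\alpha$ and $\sD=6|\alpha|^2$. So ii) holds there too.

In iii), the condition $\sg\ne0$ implies that $\alpha\ne0$ and that the arc is neither radial nor part of a circle about the origin. Hence $\Phi_\eta$ is irreducible and not linear. By \eqref{X}, $\Pi_*\sX$ is a combination of seven fixed vectors with coefficients
\[
v_1,\quad v_2,\quad|v|^2,\quad|v|^2v_1,\quad|v|^2v_2,\quad1,\quad|v|^{-2}\alpha\cdot v .
\]
The $\dot y$ components of the first five vectors form a basis of the Lie algebra. The last two have $\dot y=0$, and $\dot\eta=(\frac32i\alpha,0,\frac12i\beta)$ and $(0,1,0)$ respectively. Since $\alpha\ne0$, the seven vectors are independent modulo the radial direction.

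It remains to show that $\Phi_\eta=0$ is the only linear relation between the coefficients. Suppose that on the arc
\[
e_1|v|^{-2}\alpha\cdot v+e_0+l(v)+|v|^2m(v)=0,
\]
with $l$ linear and $m$ affine. The relation persists on the branch through the origin. Letting $v\to0$ gives in turn $e_1=0$, $e_0=0$ and $l(\alpha)=0$. After subtracting a multiple of $\Phi_\eta$ we have $l=0$. Then $m=0$, because the curve is not a line.
\end{proof}

\subsection{Expansion}
In this subsection, a polynomial is a polynomial in $(y,v,|v|^{-2},\eta)$. The fields $\sX$ and $\sR$ have polynomial coefficients.

\begin{lemma}\label{loj}
Let $\mathcal J(\fp,\mathbf t)$ be real analytic near $\mathcal F\times\{0\}$, and suppose its Taylor coefficients at $\mathbf t=0$ are polynomials. Let $g$ be a polynomial such that these coefficients do not all vanish at any point where $g\ne0$. There are $C,c>0$ such that if $\fp\in\mathcal K$, $0<h\le\frac12$ and $|g(\fp)|\ge h$, then
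\[
|\{|\mathbf t|\le h^C:|\mathcal J(\fp,\mathbf t)|\le\delta\}|\lesssim h^{-C}\delta^c\qquad(0<\delta<1).
\]
\end{lemma}

\begin{proof}
By Hilbert's basis theorem, finitely many of the coefficients have no common zero in $\{g\ne0\}$. By \L ojasiewicz's inequality, one of them is $\gtrsim h^{C'}$ in absolute value at $\fp$. So some directional derivative of $\mathcal J(\fp,\cdot)$, of bounded order, is $\gtrsim h^{C'}$ throughout $|\mathbf t|\le h^C$, if $C$ is large. Now apply the van der Corput sublevel set estimate.
\end{proof}

Take $\mathcal J=\sD(e^{t\sR}\fp)$ and $g=(\alpha\cdot v)|\nabla\Phi_\eta|^2$. Rays have bounded length in $\mathcal K$, so Lemmas~\ref{cubic}~ii) and~\ref{loj} and the coarea formula give, for $\Omega\subset S^*\F$,
\begin{align}
|\{\fp\in\mathcal K:\Pi\fp\in\Omega,\ |\nabla\Phi|\ge h\}|&\lesssim h^{-1}|\Omega|,\label{co1}\\
|\{\fp\in\mathcal K:\Pi\fp\in\Omega,\ |\nabla\Phi|\ge h,\ |\tau|\ge h,\ |\sD|\le\delta\}|&\lesssim h^{-C}\delta^c|\Omega|.\label{co2}
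\end{align}

\begin{proposition}\label{expand}
There are $C_*,C,c_*>0$ such that the following holds for $0<\rho,h,h'\le\frac12$. Let $\Omega\subset S^*\F$ be a union of at most $\rho^{-13/2}$ balls of radius $\rho$, and put
\begin{align*}
\Omega^*&:=\{\fp\in\mathcal K:\Pi\fp\in\Omega,\ |\sg(\fp)|\ge h\},\\
\cG&:=\big\{\fp\in\Omega^*:|\{|r|\le h^{C_*}:e^{r\sX}\fp\in\Omega^*\}|\ge h'\big\}.
\end{align*}
Then $|\cG|\lesssim(hh')^{-C}\rho^{c_*}|\Omega|$.
\end{proposition}

\begin{proof}
Let $\Psi_L(\fp,\mathbf t):=e^{t_{2L}\sX}e^{t_{2L-1}\sR}\cdots e^{t_2\sX}e^{t_1\sR}\fp$. Let $\mathcal J$ be the sum of the squares of the $7\times7$ minors of $\partial_{\mathbf t}(\Pi\circ\Psi_{11})$. We first claim that $\mathcal J(\fp,\cdot)\not\equiv0$ if $\sg(\fp)\ne0$.

The generic rank of $\Psi_L(\fp,\cdot)$ is nondecreasing in $L$ and at most $10$. So it is the same for $L$ and $L+1$, for some $L\le10$. Near a small generic $\mathbf t$, the image of $\Psi_L$ is then a manifold $\mathcal O\subset\{\sg\ne0\}$ to which $\sX$ and $\sR$ are tangent. After shrinking $\mathcal O$, its projection $\Pi\mathcal O$ is a manifold too.

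If $\mathcal J\equiv0$, then $\Pi\mathcal O$ has dimension at most six. By Lemma~\ref{cubic}~iii) it has dimension six, and its tangent spaces are spanned by vectors $\Pi_*\sX$. These are annihilated by the contact form, because $\eta(\dot\gamma)=\Phi_\eta=0$. But isotropic submanifolds of $S^*\F$ have dimension at most four. This proves the claim.

Cover $\mathcal K$ by $O(h^{-C})$ flow boxes $U$ for $\sX$ of size $h^{C_*}$. It suffices to bound $\kappa:=|\cG\cap U|/|\Omega|$. By \eqref{co1}, the $\sX$-orbits meeting $\cG\cap U$ have transversal measure $\lesssim|\Omega^*|/h'\lesssim|\Omega|/(hh')$. The $\sR$-orbits meeting it are fibres of $\Pi$ over $\Omega$.

Put $\kappa':=c\kappa hh'$ and $\cG_0:=\cG\cap U$. Let $\cG_{j+1}$ consist of the points of $\cG_j$ whose orbits under both flows, within $U$, spend time at least $\kappa'$ in $\cG_j$. If $c$ is small, each step removes measure at most $\kappa|\Omega|/100$. So there is a point $\fp\in\cG_{22}$, and $\Pi\Psi_{11}(\fp,\mathbf t)\in\Omega$ for a set of $\mathbf t$ of measure at least $\kappa'^{22}$. These $\mathbf t$ are $O(h^{C_*-1})$, so Lemma~\ref{loj} applies if $C_*$ is large.

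The part of this set where $\mathcal J\le\delta$ has measure $O(h^{-C}\delta^c)$. Where $\mathcal J>\delta$, the inverse function theorem in seven of the variables shows that the preimage of a $\rho$-ball has measure $O(\delta^{-C}\rho^7)$. Therefore
\[
\kappa'^{22}\lesssim h^{-C}\delta^c+\delta^{-C}\rho^{1/2}.
\]
Take $\delta$ to be a small power of $\rho$.
\end{proof}

\section{$L^2$ bounds}\label{s5}

\begin{proof}[Proof of Proposition~\ref{L2}]
The circles through $y=(y_2,z)$ are parametrised by $v$. Write the point on such a circle with second coordinate $y_2+r$ as $(y_2+r,\,z+r\Gamma(y,v,r))$, where $\Gamma$ is smooth. Then
\[
A^*Af(y)=\int S_{y_2,r}[f(y_2+r,\cdot)](z)\,dr,\qquad S_{y_2,r}\,g(z):=\int g(z+r\Gamma)\,\mathfrak b(y,v,r)\,dv,
\]
where $\mathfrak b$ is smooth and supported where $|r|$ is small. It suffices to show that $S_{y_2,r}$ has norm $O((1+\lambda|r|)^{-1})$ on functions with frequency $|k_z|\sim\lambda$. This is trivial for $\lambda|r|\le1$.

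For any $k_2$, let $\eta$ be the covector $(k_2,k_z)$ at $y$. Then
\[
k_z\cdot\Gamma(y,v,0)=\frac{\Phi_\eta(v)}{\operatorname{Re}v}-k_2 .
\]
Given a critical point in $v$, choose $k_2$ so that $\Phi_\eta$ vanishes there. Lemma~\ref{cubic}~i) shows that the critical point is nondegenerate. By compactness this holds uniformly for small $r$.

We apply stationary phase to $\int e^{irk_z\cdot\Gamma}\mathfrak b\,dv$. Up to an error which decays rapidly in $\lambda|r|$, the operator $S_{y_2,r}$ is $(\lambda|r|)^{-1}$ times a finite sum of Fourier integral operators of order zero. Their phases have the form $k_z\cdot z+r\varphi(z,k_z)$, with mixed Hessian $I+O(r)$. They are uniformly bounded on $L^2$ by H\"ormander's theorem \cite{Ho}. Only finitely many derivatives of $\fa$ are used.
\end{proof}

\section{Large values of the linearised operator}\label{s6}

Identify $\R^6$ and $\R^4$ with the duals of $\cP_2^2$ and $\cP_1^2$. Let $\pi_s:\R^6\to\R^4$ be the adjoint of \eqref{model}, and define
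\[
\cL F(w):=\int_{-1}^1F(s,\pi_sw)\,ds .
\]
The Fourier transform $\hat F(s,\theta)$, the spectrum of $F$ and multipliers applied to $F$ all refer to the second variable. Note that $m(D)\cL F=\cL F'$, where $\hat F'=(m\circ\pi_s^*)\hat F$.

\begin{proposition}\label{inverse}
For each $\varepsilon>0$ there is $c=c(\varepsilon)>0$ such that the following holds for large $R$. Suppose that $F\in L^2$, $\|F\|_\infty\le1$, and the spectrum of $F$ lies in $\{|\theta|\sim1,\ |\det\theta|\ge R^{-c}\}$. Then there is a family of multipliers $\chi$ with these properties.
\begin{enumerate}
\item[i)] Each $\chi$ is supported in a sector of aperture $R^{-1+\varepsilon}$. Moreover $\|\check\chi\|_1\lesssim1$ and $\sum|\chi|^2\lesssim1$.
\item[ii)] Outside a set of measure $R^{1-c}\|F\|_2^2$, every $w\in B_R$ with $|\cL F(w)|\ge R^{-c}$ satisfies $|\cL\chi(D)F(w)|\ge R^{-\varepsilon}$ for some $\chi$.
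\end{enumerate}
\end{proposition}

\subsection{Two preliminary estimates}

\begin{lemma}\label{orth}
Let $F$ have spectrum in $\{|\theta|\sim1\}$, and let $Q$ have size $R$. Then
\[
\int|\cL F|^2\omega_Q\lesssim\mathfrak m\,\min\{R^6\|F\|_\infty^2,\ R^2\|F\|_2^2\}
\]
with $\mathfrak m=R^{-1/2}$. If $|\theta(s)|\ge h$ on the support of $\hat F$, one can take $\mathfrak m=(hR)^{-1}$.
\end{lemma}

\begin{proof}
Suppose that $\xi$ lies within $O(R^{-1})$ of the spectrum of $F(s,\pi_s\cdot)$. Then $|\xi(s)|\lesssim R^{-1}$, and in the second case also $|\xi'(s)|\gtrsim h$, as we may assume $hR$ is large. For fixed $\xi$ this confines $s$ to a set of measure $O(\mathfrak m)$.

Multiply by bump functions with spectrum in $B(0,R^{-1})$, and apply the Cauchy--Schwarz inequality in $s$ on the Fourier side. This bounds the left side by $\mathfrak m\iint|F(s,\pi_sw)|^2\omega_Q\,dw\,ds$. The kernel of $\pi_s$ has dimension two, so both bounds follow.
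\end{proof}

The proof applies equally to any integrable weight of the form $(1+|w|/R)^{-n}$.

We use the following case of \cite[Theorem 1.16 and Lemma 2.2]{BCT}. Suppose $u_1,\dots,u_6$ have spectra in the $R^{-1}$-neighbourhoods of hypersurfaces in $\R^6$ of bounded diameter and $C^2$ norm, whose normals are uniformly transversal. Then, for any ball $B$ of radius $R$,
\begin{equation}\label{bct}
\int_B\prod_j|u_j|^{2/5}\lesssim_\epsilon R^{\epsilon-6/5}\prod_j\|u_j\|_2^{2/5}.
\end{equation}

\begin{lemma}\label{multi}
Let $Q$ be a cube of side $R$ and $0<\nu<\frac12$. Let $u_i$, $1\le i\le10$, be bounded functions, not necessarily distinct, with spectra $U_i\subset B(0,\nu^{-1})$. Suppose there are functions $\psi_i$ such that $\|\psi_i\|_{C^2}\le\nu^{-1}$, $|\psi_i|\le(\nu R)^{-1}$ on $U_i$, and
\[
\max_i|\nabla\psi_i(\xi_i)\cdot\zeta|\ge\nu|\zeta|\qquad\text{for all }\xi_i\in U_i,\ \zeta\in\R^6 .
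\]
If $\mathcal A:=\max_i\int|u_i|^2\omega_Q\le\nu^{-1}R^{11/2}$, then
\[
|\{w\in Q:\min_i|u_i(w)|\ge\nu\}|\lesssim\nu^{-C}R^{-1/12}\mathcal A .
\]
\end{lemma}

\begin{proof}
By Chebyshev's inequality we may assume that $R$ exceeds a large power of $\nu^{-1}$. Multiply each $u_i$ by a bump function adapted to $Q$ with spectrum in $B(0,R^{-1})$. Split the spectra into cubes of side $\nu^{C_0}$, and choose one cube for each $i$. This costs a power of $\nu$.

Six of the gradients at the centres of the chosen cubes have determinant $\gtrsim\nu^C$. Make them orthonormal by a linear change of variables, and dilate the cubes to unit size. If $C_0$ is large, the level sets of the corresponding $\psi_i$ are now uniformly transversal and uniformly $C^2$.

Apply \eqref{bct} on $\nu^{-C}$ balls of radius $\nu^CR$ covering the image of $Q$. This gives the bound $\nu^{-C}R^{\epsilon-6/5}\mathcal A^{6/5}\le\nu^{-C-1}R^{\epsilon-1/10}\mathcal A$.
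\end{proof}

\subsection{Narrowing the sector}
The group $\mathrm{GL}(2,\R)$ acts on pairs of polynomials, and the action commutes with $\pi_s^*$. Any $\theta$ with $\det\theta\ne0$ can be moved to $(1,\sigma)$.

\begin{lemma}\label{step}
There are $c_1,C_1,\kappa_0>0$ such that the following holds for large $K$, $0<\kappa\le\kappa_0$ and $R\ge K^{C_1}/\kappa$. Let $\|F\|_\infty\lesssim1$. Suppose the spectrum of $F$ lies within $O(\kappa)$ of $\{\varrho\theta_0:\varrho\sim1\}$, where $|\theta_0-(1,\sigma)|\lesssim\kappa_0$. Let $\{\chi_J\}$ be a smooth partition of unity of this region into sectors of aperture $\kappa K^{-c_1}$. Then
\[
|\cL F|\lesssim K^{-c_1}+\max_J|\cL\chi_J(D)F|
\]
on $B_R$, outside a set of measure $O(K^{-c_1}R\|F\|_2^2)$.
\end{lemma}

\begin{proof}
\emph{Rescaling.} We may assume $\theta_0=(1,\sigma)$. Apply the map
\[
(\xi_1,\xi_2)\mapsto(\xi_1,\kappa^{-1}(\xi_2-\sigma\xi_1))
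\]
to $\xi$ and to $\theta$, and the dual maps to the spatial variables. We keep the same letters.

Now $\xi$ ranges over the six-dimensional space $\Xi\subset\cP_2\times\cP_3$ on which the $\sigma^2$ coefficient of $\xi_1$ is $-\kappa$ times the $\sigma^3$ coefficient of $\xi_2$. We still have $\pi_s^*\theta=(\sigma-s)\theta$. On the spectrum of $F$, $|\theta|\sim1$ and $\theta_1\sim1$ on $[-2,2]$. Lemma~\ref{orth} remains valid, uniformly in $\kappa$.

For $\xi,\zeta\in\Xi$ define
\[
\xi\times\zeta:=\xi_2\zeta_1-\xi_1\zeta_2 .
\]
This lies in $\cP_4$, because the leading terms cancel. In particular $\theta\times\zeta\in\cP_3$.

The spectrum of $G:=\cL F$ lies on the hypersurface $\mathcal M=\{(\sigma-s)\theta\}$, and its parametrisation by $(s,\theta)$ is bi-Lipschitz. Near $\mathcal M$ the root $s=s(\xi)$ of $\xi_1$ is a smooth function, and $\psi(\xi):=\xi_2(s(\xi))$ vanishes on $\mathcal M$. On $\mathcal M$,
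\begin{equation}\label{grad0}
\nabla s\cdot\zeta=-\frac{\zeta_1(s)}{\theta_1(s)},\qquad\nabla\psi\cdot\zeta=-\frac{(\theta\times\zeta)(s)}{\theta_1(s)} .
\end{equation}

Split each $\chi_J(D)F$ using intervals in $s$ and smooth cubes in $\theta$, all of size $K^{-1}$. This gives $G=\sum_\iota G_\iota$ with $O(K^5)$ terms. Their spectra have diameter $O(K^{-1})$ and bounded overlap, and $|G_\iota|+|\nabla G_\iota|\lesssim1$. Put $\mathcal S^2:=\sum|G_\iota|^2$.

We will show that in each cube $Q$ of side $K^{C_1}$ the exceptional set has measure
\begin{equation}\label{exc}
\lesssim K^{-c_1}\int\mathcal S^2\omega_Q .
\end{equation}
This suffices. In the original coordinates these cubes have diameter $O(K^{C_1}/\kappa)=O(R)$, so the weights of those meeting $B_R$ sum to $O((1+|w|/R)^{-50})$. Lemma~\ref{orth}, applied to each $G_\iota$ in the original coordinates, and Plancherel's theorem then give the stated bound.

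Tile $Q$ by cubes $q$ of side $K$. Call $\iota$ \emph{significant} for $q$ if $\sup_{2q}|G_\iota|\ge K^{-10}$. Call $q$ \emph{narrow} if there is a unit vector $\zeta\in\Xi$ such that $|\nabla\psi\cdot\zeta|\le K^{-2/3}$ at the centre of the spectrum of every significant $G_\iota$. Otherwise $q$ is \emph{broad}.

\emph{Broad cubes.} Choose six significant indices $\iota_j$ maximising the absolute determinant of their gradients $\nabla\psi$. By Cramer's rule, every other significant gradient is a combination of these with coefficients at most $1$. Thus $\max_j|\nabla\psi(\xi_j)\cdot\zeta|\gtrsim K^{-2/3}|\zeta|$ at the centres, and therefore for all $\xi_j$ in the six spectra.

By the gradient bound, there are $w_j\in cK^{-10}\mathbb Z^6\cap B(0,CK)$ such that $|G_{\iota_j}(\cdot+w_j)|\ge K^{-11}$ on the ball of radius $cK^{-10}$ at the centre of $q$. There are $K^{O(1)}$ possible choices of the $\iota_j$ and $w_j$. For each choice, Lemma~\ref{multi} applies on $Q$ with $\nu=K^{-11}$; the bound on $\mathcal A$ comes from Lemma~\ref{orth}. So the broad cubes have total measure
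\[
\lesssim K^{C-C_1/12}\int\mathcal S^2\omega_Q,
\]
which is acceptable if $C_1$ is large.

\emph{Narrow cubes.} Fix a narrow cube $q$ and its vector $\zeta$. Put
\[
\nu_1:=K^{-1/2},\qquad\nu_{k+1}:=\nu_k^{c'}\quad(k=1,2,3),\qquad\ell:=\nu_4^{1/2},
\]
where $c'$ is a small absolute constant. We will take $c_1$ so small that $K^{-c_1}\ge\ell^{1/3}$.

By \eqref{grad0}, $|(\theta\times\zeta)(s)|\le\nu_1$ on the spectrum of each significant piece. If $|\zeta_1|\le\ell$, this forces $|\zeta_2(s)|\lesssim\ell$, where $\zeta_2$ is a cubic with $|\zeta_2|\sim1$. All significant pieces then lie over a set of $s$ of measure $O(\ell^{1/3})$, and so $|G|\lesssim\ell^{1/3}$ on $q$. We may therefore assume $|\zeta_1|\ge\ell$.

Suppose that $\theta,\theta'$ are in the frequency region and $|\theta\times\zeta|+|\theta'\times\zeta|\lesssim\nu_4$. The identity
\[
\zeta_1\,(\theta\times\theta')=\theta_1'\,(\theta\times\zeta)-\theta_1\,(\theta'\times\zeta)
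\]
gives $|\theta\times\theta'|\lesssim\ell$. In the original coordinates this reads $|\theta\times\theta'|\lesssim\kappa\ell$. There $\theta'$ is close to a multiple of $(1,\sigma)$, so the map $\theta\mapsto\theta\times\theta'$ is uniformly injective modulo $\R\theta'$. The angle between $\theta$ and $\theta'$ is therefore $O(\kappa\ell)$.

Hence only $O(1)$ sectors $J$ meet $\{|\theta\times\zeta|\le C\nu_4\}$. Remove their contributions from $G$, and call the remainder $G^\circ$. It suffices to prove that $|G^\circ|\lesssim\ell^{1/3}$ on $q$, outside a set of measure $O(K^{-c_1}\int\mathcal S^2\omega_q)$. Summing over $q$ then gives \eqref{exc}.

Let $\psi_i(\xi):=(\xi\times\zeta)^{(i)}(s(\xi))$, where the derivative is in $\sigma$. On $\mathcal M$ we have $\psi_0=0$ and $\psi_i=i\,(\theta\times\zeta)^{(i-1)}(s)$ for $i\ge1$. By \eqref{grad0}, for $\tilde\zeta\in\Xi$,
\begin{equation}\label{gradi}
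\nabla\psi_i\cdot\tilde\zeta=(\tilde\zeta\times\zeta)^{(i)}(s)-\psi_{i+1}\,\tilde\zeta_1(s)/\theta_1(s).
\end{equation}
Near $\mathcal M$ write $1=m_0+\dots+m_4$, where
\[
m_k:=\big(1-\chi_0(\psi_{k+1}/\nu_{k+1})\big)\prod_{i=1}^k\chi_0(\psi_i/\nu_i)\quad(k\le3),\qquad m_4:=\prod_{i=1}^4\chi_0(\psi_i/\nu_i).
\]

On the support of $m_4$ we have $|\theta\times\zeta|\lesssim\nu_4$, so $m_4(D)G^\circ=0$. The multiplier $m_0$ annihilates the significant pieces. Its kernel has $L^1$ norm $O(K^3)$ and decays rapidly beyond scale $K^{1/2}$. Hence $|m_0(D)G^\circ|\lesssim K^{-1}$ on $q$.

Let $k\in\{1,2,3\}$. Split $[-1,1]$ into intervals $I$ of length about $\ell$, each a union of the earlier intervals. Write $m_k(D)G^\circ=\sum_Iu_I$ accordingly. For fixed $s$ the $\psi_i$ are linear in $\theta$, so each factor of $m_k\circ\pi_s^*$ is the Fourier transform of a measure of bounded mass. Thus $|u_I|\lesssim\ell$.

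At a point where $|m_k(D)G^\circ|\ge\ell^{1/3}$, there are consequently five pairwise nonadjacent intervals with $|u_I|\gtrsim\ell^{4/3}$. List each of these five functions twice, once with $\psi_0$ and once with $\psi_k$. On their spectra
\[
|\psi_1|\le2\nu_1,\qquad|\psi_k|\le2\nu_k,\qquad|\psi_{k+1}|\ge\nu_{k+1}.
\]

We check transversality with $\nu:=\nu_{k+1}^5$; note that $\nu\ge\nu_1$. Suppose $|\tilde\zeta|=1$ and the ten quantities \eqref{gradi}, at some points of the spectra, are all at most $\nu$. Those with $i=0$ give $|\tilde\zeta\times\zeta|\lesssim\ell^{-4}\nu$, by Lagrange interpolation. Those with $i=k$ then give $|\tilde\zeta_1|\lesssim\ell^{-6}\nu/\nu_{k+1}$. Since $|\zeta_1|\ge\ell$, it follows that
\[
|\tilde\zeta|\lesssim\ell^{-7}\nu/\nu_{k+1}\le\nu_{k+1}^{1/2},
\]
which is a contradiction.

Lemma~\ref{multi} therefore applies on cubes of side $\nu_k^{-1}$, with Lemma~\ref{orth} again providing the bound on $\mathcal A$. By almost orthogonality, $\int|u_I|^2\omega_q\lesssim\int\mathcal S^2\omega_q$. Summing over these cubes and over the choices of intervals,
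\[
|\{w\in q:|m_k(D)G^\circ|\ge\ell^{1/3}\}|\lesssim\nu_{k+1}^{-C}\nu_k^{1/12}\int\mathcal S^2\omega_q .
\]
For small $c'$ the factor is at most $\nu_k^{1/24}\le\ell^{1/3}$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{inverse}]
First suppose that the spectrum lies in the $\kappa_0$-ball about $(1,\sigma)$. Let $K:=R^{\varepsilon'}$, with $\varepsilon'$ a small multiple of $\varepsilon$. Apply Lemma~\ref{step} with $\kappa=\kappa_0$, then to each resulting piece with $\kappa=\kappa_0K^{-c_1}$, and so on while $R\ge K^{C_1}/\kappa$.

There are $O_\varepsilon(1)$ steps, and the final aperture is at most $R^{-1+\varepsilon/2}$. The multipliers $\chi$ are products of one $\chi_J$ from each step, so they satisfy i). At each step the squared $L^2$ norms of the pieces sum to $O(\|F\|_2^2)$. Thus
\[
|\cL F|\lesssim_\varepsilon K^{-c_1}+\max_\chi|\cL\chi(D)F|
\]
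on $B_R$, outside a set of measure $O_\varepsilon(K^{-c_1}R\|F\|_2^2)$.

In general, split the spectrum into $O(R^{4c})$ balls of radius a small multiple of $R^{-c}$. Move each centre to $(1,\sigma)$ by a matrix of norm $O(R^c)$ with bounded inverse. All resulting losses are $R^{O(c)}$, and they are absorbed if $c$ is small in terms of $\varepsilon$.
\end{proof}

\section{Proof of Proposition~\ref{level}: $L^p$ theory}\label{s7}

\subsection{The initial decomposition}
Put $\rho:=\lambda^{-1/2}$. A small absolute constant $\varepsilon$ will be chosen at the end of the section. The other parameters are
\[
h_0:=\lambda^{-c_0},\qquad h_1:=h_0^2,\qquad h_{j+1}:=h_j^{N_j}\quad(j=1,2,3),\qquad R:=h_3/\rho .
\]
The large absolute constants $N_1,N_2,N_3$ are chosen in this order. Then $c_0$ is taken so small that $h_4^C\ge\rho^{\min\{\varepsilon,c(\varepsilon)\}}$ for all the absolute constants $C$ which occur below. Here $c(\varepsilon)$ comes from Proposition~\ref{inverse}.

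Split $\fa=\sum_I\fa_I$ smoothly over intervals $I$ of length $h_1$ in $s$, and let $G_I:=HA[\fa_I]f$. Since $|G_I|\lesssim h_1$, at each point of the level set
\begin{equation}\label{three}
|G_I|\ge4h_1^2\quad\text{for three intervals at mutual distance at least }10h_1 .
\end{equation}

The level set lies in a fixed compact set. Around $w_0=(x_0,t_0)$ use the coordinates
\[
w=(X,t')\mapsto(x_0\exp(\lambda^{-1}X),\ t_0+\lambda^{-1}t').
\]
Let $w_0$ range over a net such that the images of $B_R$ cover that compact set and the images of $B_{3R}$ have bounded overlap. Measures in $w$ must be multiplied by about $\lambda^{-6}$ to return to $(x,t)$.

\subsection{Linearisation}
Write $f=\sum_Tf_T$, where $f_T:=\varphi_T\cdot\vartheta_T(D)f$. The $\vartheta_T$ come from a smooth partition of the frequency annulus into sectors of aperture $\rho$. The $\varphi_T$ come from a partition of unity by Schwartz functions adapted to $\rho$-cubes, with spectra in $B(0,\rho^{-1})$. Let $\fq_T=(y_T,\eta_T)\in S^*\F$ record the centres of the cube and of the sector. By Plancherel's theorem and Bernstein's inequality,
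\begin{equation}\label{packets}
\sum_T\|f_T\|_2^2\lesssim\|f\|_2^2,\qquad\|f_T\|_\infty\lesssim\rho^{-3}\|f_T\|_2 .
\end{equation}
Since $f$ is bounded, the sum over $y_T$ in a fixed compact set is also $O(1)$.

\begin{lemma}\label{lin}
For each $w_0$ and $I$ there is a function $F=\sum_TF_T$, supported where $s\in2I$ and with spectrum in $\{|\theta|\sim1\}$, such that:
\begin{enumerate}
\item[i)] $\|F\|_\infty\lesssim1$, and $A[\fa_I]f=\cL F+O(h_3)$ on $B_{3R}$;
\item[ii)] $\operatorname{dist}(\Pi\fp(w_0,s,\theta),\fq_T)\lesssim\rho/h_3$ on the support of $\hat F_T$;
\item[iii)] $\|F_T\|_\infty\lesssim\|f_T\|_\infty$ and $\|F_T\|_2\lesssim\lambda^2\|f_T\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma(s)$ be the circle belonging to $w_0$. Its conormal space at $s$ is dual to the hyperplane $\{y_2=0\}$. So there is an isomorphism $E(s):\R^4\to\{y_2=0\}$ with $k\cdot E(s)z=\theta\cdot z$ whenever the conormal $k$ corresponds to $\theta$ in \eqref{model}.

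Parametrise the circle belonging to $w$ so that its $y_2$ coordinate agrees with that of $\gamma$. It is then
\[
\gamma(s)+\lambda^{-1}E(s)\pi_sw+O(\lambda^{-2}R^2).
\]
Absorb $d\phi/ds$ into $\fa_I$. Fix a Schwartz function $\varphi$ with compact spectrum and $\varphi(0)=1$, and a mollifier $\psi_\rho$ supported in $[-\rho,\rho]$. Set
\[
F[f](s,z):=\varphi(\rho z)\int\psi_\rho(s-s')\,\fa_I(w_0,s')\,f\big(\gamma(s')+\lambda^{-1}E(s')z\big)\,ds' .
\]
We have $|\nabla f|\lesssim\lambda$, $\lambda^{-1}R^2=h_3^2$ and $\rho R=h_3$. So $F[f]$ satisfies i), and it has the stated support and spectrum. The functions $F[f_T]$ satisfy iii).

Let $s_T$ be the parameter at which $\gamma$ has the same $y_2$ coordinate as $y_T$. By the decay of $\varphi$ and $\varphi_T$, the function $F[f_T]$ is $O(\lambda^{-N})$, summably in $T$, unless
\[
|z|\le\rho^{-1}h_3^{-1/2},\qquad|s-s_T|\le\rho h_3^{-1/2},\qquad|\gamma(s_T)-y_T|\le\rho/h_3 .
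\]
In this region it is also $O(\lambda^{-N})$ if $|\eta_T(\dot\gamma(s_T))|\ge\rho/h_3$. Indeed, expand $f_T$ as a Fourier integral; each integration by parts in $s'$ then gains a factor $h_3$.

Put $F_T:=0$ if $y_T$ is too far from $\gamma(s_T)$ or if $\eta_T$ is not tangent in this sense. Otherwise let $F_T$ be the restriction of $F[f_T]$ to $|s-s_T|\le\rho/h_3$. Then ii) holds, and $\sum F_T=F[f]+O(\lambda^{-N})$.
\end{proof}

By ii), the supports of the $\hat F_T$ have overlap $O(h_3^{-C})$.

We also need a count. Let $\cG\subset\mathcal K$ and $\Lambda\ge1$. Say that a pair $(w_0,T)$ is \emph{attached} to $\cG$ if $\cG$ contains the $\rho$-ball about some flag $\fp=\fp(w_0,s,\theta)$ with $\operatorname{dist}(\Pi\fp,\fq_T)\le\Lambda\rho$. Choose one ball for each attached pair. These balls have overlap $O((\Lambda/h_3)^C)$, so
\begin{equation}\label{count}
\#\{\text{pairs attached to }\cG\}\lesssim(\Lambda/h_3)^C\rho^{-10}|\cG| .
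\end{equation}

\subsection{Double roots}
Let $m_I$ be a bump function adapted to the $h_2$-neighbourhood of
\[
\{(\sigma-s)^2e:s\in2I,\ e\in\R^2,\ |e|\sim1\},
\]
and equal to $1$ on that neighbourhood. Let $\tilde G_I$ be $G_I$ times a cutoff which equals $1$ on $B_{2R}$ and is supported in $B_{3R}$. Put $u_I:=m_I(D)\tilde G_I$. By Lemma~\ref{lin}~i), on $B_R$,
\begin{equation}\label{split}
G_I=u_I+\cL F'+O(h_2^{-C}h_3),\qquad\hat F':=\big[(1-m_I)(1-\chi_0(\tau/h_2))\big]\circ\pi_s^*\cdot\hat F .
\end{equation}
We choose $N_2$ so that the error is less than $h_1^2$. On the support of $\hat F'$ we have $|\theta(s)|\gtrsim h_2$ and $|\tau|\gtrsim h_2$.

On the support of $m_I$, let $s(\xi)$ be the value of $s$ which minimises $|\xi'(s)|$, and put $\psi_j(\xi):=\xi_j(s(\xi))$ for $j=1,2$. Then $\psi_j=O(h_2)$ and $\nabla\psi_j\cdot\zeta=\zeta_j(s(\xi))+O(h_2|\zeta|)$.

A quadratic polynomial is determined by three values. So for three intervals as in \eqref{three}, the $u_I$, each listed with $\psi_1$ and $\psi_2$, satisfy the transversality hypothesis of Lemma~\ref{multi} with $\nu=h_1^3$. We apply that lemma on the cubes of side $h_2^{-1}$ meeting $B_R$. The bound on $\mathcal A$ follows from Lemma~\ref{lin}~i) and the first case of Lemma~\ref{orth}.

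Now sum over the cubes, over $w_0$ and over the triples, and use Proposition~\ref{L2}. The set where $|u_I|\ge h_1^2$ for three separated intervals has measure
\[
\lesssim h_1^{-C}h_2^{1/12}\max_I\|G_I\|_2^2\lesssim h_1^{-C}h_2^{1/12}\lambda^{-1}(\log\lambda)\|f\|_2^2 .
\]
This is acceptable if $N_1$ is large. By \eqref{three} and \eqref{split}, it remains to fix $I$ and bound the total measure of the sets $\{w\in B_R:|\cL F'|\ge2h_1^2\}$ by $O(h_1^2\lambda^{-1}\|f\|_2^2)$.

\subsection{Small determinant}
Write $F'=F^{\rm sing}+F^{\rm reg}$, where $F^{\rm sing}:=\chi_0(\det(D)/h_4)F'$. Decompose each $F_T$ in the same way.

Fix $T$. Apply \eqref{co1} and \eqref{co2} to the ball of radius $C\rho/h_3$ about $\fq_T$, which has measure $O(h_3^{-9}\rho^9)$. With \eqref{dict}, Lemma~\ref{lin}~ii) and \eqref{count}, this gives
\[
\#\{w_0:F_T'\ne0\}\lesssim h_3^{-C}\rho^{-1},\qquad\#\{w_0:F_T^{\rm sing}\ne0\}\lesssim h_3^{-C}h_4^c\rho^{-1}.
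\]
Since $\lambda^{-6}R\lambda^4\le\rho^3$, Lemma~\ref{lin}~iii) and \eqref{packets} yield
\begin{align}
\sum_{w_0}\lambda^{-6}R\|F^{\rm reg}\|_2^2&\lesssim h_3^{-C}\lambda^{-1}\|f\|_2^2,\label{mass}\\
\sum_{w_0}\lambda^{-6}R\|F^{\rm sing}\|_2^2&\lesssim h_3^{-C}h_4^c\lambda^{-1}\|f\|_2^2 .\notag
\end{align}
By Lemma~\ref{orth} and Chebyshev's inequality, the set where $|\cL F^{\rm sing}|\ge h_1^2$ is acceptable if $N_3$ is large.

\subsection{The main term}
We have $\|F^{\rm reg}\|_\infty\le h_4^{-C}$, and $|\det\theta|\ge h_4$ on the spectrum. Apply Proposition~\ref{inverse} to $h_4^CF^{\rm reg}$. By \eqref{mass} and the choice of $c_0$, the exceptional sets are acceptable. At any remaining point with $|\cL F^{\rm reg}|\ge h_1^2$, there is a $\chi$ such that
\begin{equation}\label{onechi}
|\cL\chi(D)F^{\rm reg}(w)|\ge\rho^\varepsilon .
\end{equation}

From now on, $X\lessapprox Y$ means $X\lesssim\rho^{-C\varepsilon}Y$ with $C$ absolute. Let $\theta_\chi$ be the direction of a point in the spectrum of $\chi(D)F^{\rm reg}$, and write $\fp_\chi(s):=\fp(w_0,s,\theta_\chi)$. By Lemma~\ref{lin}~ii),
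\begin{equation}\label{near}
\chi(D)F_T^{\rm reg}(s,\cdot)\ne0\quad\Longrightarrow\quad\operatorname{dist}(\Pi\fp_\chi(s),\fq_T)\le\Lambda\rho,\qquad\Lambda:=C\rho^{-2\varepsilon}.
\end{equation}
So for each $s$ only $\lessapprox1$ packets contribute. Each is $\lessapprox\min\{1,\rho^{-3}\|f_T\|_2\}$ in size.

Put $h:=\rho^{C'\varepsilon}$, with $C'$ large and absolute. The packets with $\|f_T\|_2\le h\rho^3$ contribute less than $\rho^\varepsilon/4$ to \eqref{onechi}. By \eqref{gsmall}, so do the $s$ with $|\sg(\fp_\chi(s))|\le2h$. Discard both.

Sort the other packets into $O(\log\lambda)$ classes $\mathbb T_j$, on which $\|f_T\|_2\sim2^j$. By the remark after \eqref{packets},
\[
\#\mathbb T_j\lessapprox\rho^{-6}.
\]
This is where the boundedness of $f$ meets the geometry. Let $\Omega_j$ be the union of the balls of radius $C\Lambda\rho$ about the $\fq_T$ with $T\in\mathbb T_j$. If $\varepsilon$ is small, it is a union of at most $\rho^{-13/2}$ balls of radius $\rho$, and $|\Omega_j|\lessapprox\rho^9\#\mathbb T_j$.

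Let $F^j:=\sum_{T\in\mathbb T_j}F_T^{\rm reg}$. Partition the retained values of $s$ into $\lessapprox1$ sets $S$, each of diameter at most a small multiple of $h^{C_*}$. By pigeonholing, at each point satisfying \eqref{onechi} there are $j$ and $S$ with
\begin{equation}\label{rich}
|\cL(1_S\chi(D)F^j)(w)|\gtrapprox1 .
\end{equation}
Call $(\chi,S)$ \emph{rich} for $(w_0,j)$ if \eqref{rich} holds for some $w$.

In that case the set $S'$ of $s\in S$ with $\chi(D)F^j(s,\cdot)\ne0$ has measure $\gtrapprox1$. Let $\cG_j$ be the set of Proposition~\ref{expand} for $\Omega_j$, $h$ and a suitable $h'\gtrapprox1$. By \eqref{near}, and since $\fp_\chi$ is an orbit of $\sX$, the set $\cG_j$ contains the $\rho$-ball about $\fp_\chi(s)$ for every $s\in S'$. So every packet $T$ contributing to a rich pair has $(w_0,T)$ attached to $\cG_j$. By \eqref{count} and Proposition~\ref{expand}, the number of attached pairs is
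\[
\lessapprox\rho^{-10}|\cG_j|\lessapprox\rho^{c_*-1}\#\mathbb T_j .
\]

Finally use Chebyshev's inequality, Lemma~\ref{orth}, the bound $\sum|\chi|^2\lesssim1$ and Lemma~\ref{lin}~iii). The total measure of the points satisfying \eqref{rich} is
\[
\lessapprox\sum_j\sum_{w_0}\lambda^{-6}R\sum_{(\chi,S)\text{ rich}}\|1_S\chi(D)F^j\|_2^2
\lessapprox\sum_j\rho^3\,4^j\,\rho^{c_*-1}\#\mathbb T_j\lesssim\rho^{c_*}\lambda^{-1}\|f\|_2^2 .
\]
The constant $c_*$ does not depend on $\varepsilon$. Choose $\varepsilon$ so small that the implicit loss is at most $\rho^{-c_*/2}$. This proves Proposition~\ref{level}, and hence Theorem~\ref{local}. \qed

\section{The global maximal function}\label{s8}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $G=\F$ and $2<p<\infty$. Let $X_1,X_2$ be the left invariant horizontal vector fields. Suppose that $u=2^{-l}(X_1g_1+X_2g_2)$ with $l\ge0$, and put $\mathcal N:=\|u\|_p+\|g_1\|_p+\|g_2\|_p$.

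After multiplication by a fixed cutoff, the part of $u$ at frequency $\lambda\ge1$ has $L^p$ norm $O(\min\{1,\lambda2^{-l}\}\mathcal N)$. The part at frequencies below $1$ has norm $O(2^{-l}\mathcal N)$. Here $\mathcal N$ may be replaced by its local version. Sum Theorem~\ref{local} over dyadic $\lambda$, and then sum $p$th powers over left translates of the cutoff. For some $\delta>0$ we obtain
\begin{equation}\label{unit}
\big\|\sup_{1\le t\le2}|A_tu|\big\|_p\lesssim2^{-\delta l}\mathcal N .
\end{equation}

Let $\Delta:=-X_1^2-X_2^2$ and $H_j:=e^{-4^j\Delta}$. Put
\[
u_j:=(H_{j-1}-H_j)f=2^j(X_1g_{j,1}+X_2g_{j,2}),\qquad g_{j,n}:=-2^{-j}X_n\int_{4^{j-1}}^{4^j}e^{-r\Delta}f\,dr .
\]
The spectral theorem gives an estimate on $L^2$, and heat kernel bounds give one on $L^\infty$. Interpolating,
\[
\sum_j\big(\|u_j\|_p^p+\|g_{j,1}\|_p^p+\|g_{j,2}\|_p^p\big)\lesssim\|f\|_p^p .
\]

For $2^j\le t\le2^{j+1}$, write $f=H_jf+\sum_{l\ge0}u_{j-l}$. The term $|A_tH_jf|$ is dominated by the Hardy--Littlewood maximal function $M_{HL}f$ of $\F$. Therefore
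\[
Mf\lesssim M_{HL}f+\sum_{l\ge0}\Big(\sum_j\sup_{2^j\le t\le2^{j+1}}|A_tu_{j-l}|^p\Big)^{1/p}.
\]
By \eqref{unit} and the automorphic dilations, the $l$th term has $L^p$ norm $O(2^{-\delta l}\|f\|_p)$.
\end{proof}

\section{Groups of higher step}\label{s9}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $G$ be free of rank two, step $r$ and dimension $n$. The formula for the tangent vector in Section~\ref{s4} now gives
\[
\eta(\dot\gamma(v))=\alpha\cdot iv+|v|^2P(v),\qquad P(v)=\sum_{k=1}^{r-1}\frac{(-1)^k}{(k+1)!}\,\eta\big((\operatorname{ad}v)^{k-1}Z\big).
\]
Since $G$ is free, $P$ can be any polynomial of degree at most $r-2$. Take $\alpha=1$, and let $-P$ be the Taylor polynomial of degree $r-2$ of $|v|^{-2}\alpha\cdot iv$ at $v=1$. Then
\[
\eta(\dot\gamma(v))=O(|v-1|^{r-1}).
\]

For small $\rho$, let $f$ be a bump function equal to $1$ on
\[
\{\exp Y:|Y|\le C\rho,\ |\eta(Y)|\le C\rho^2\},
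\]
with $\|f\|_p^p\sim\rho^{n+1}$. Consider the points $x=\exp(Y)\exp(-v)$ with $Y\in[\mathfrak g,\mathfrak g]$, $|Y|\le\rho$ and $|v-1|\le\rho^{1/(r-1)}$. They form a set of measure about $\rho^{n-2+2/(r-1)}$.

Fix such an $x$. Near $t=|v|$, the function $t\mapsto\eta(\log(x\exp(tv/|v|)))$ has derivative close to $1$. So it vanishes at some $t=|v|+O(\rho)$. Along the circle of centre $x$ and radius $t$, within distance $\rho$ of that point, $\eta\circ\log$ has derivative $O(\rho)$. Thus $f=1$ on an arc of length about $\rho$, and $Mf(x)\gtrsim\rho$.

Boundedness of $M$ on $L^p$ therefore forces $\rho^{p+n-2+2/(r-1)}\lesssim\rho^{n+1}$ as $\rho\to0$. This is the stated inequality.
\end{proof}

\end{document}
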